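\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}

\begin{document}

\title{Where triple systems first accumulate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We locate the smallest accumulation point of the set of Tur\'an densities of single $3$-uniform hypergraphs to within $0.0005$. Only finitely many of these densities lie below $0.23157$, while infinitely many lie below $\sqrt3-3/2=0.23205\ldots$. The main step is to prove that the jumping conjecture of Erd\H{o}s, though false in general, holds for $3$-uniform hypergraphs without long ladders.
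\end{abstract}

\maketitle

\section{Introduction}

A \emph{$k$-graph} $H$ is a finite set $V(H)$ together with a collection of $k$-element subsets, called edges. Let $\cF$ be a family of $k$-graphs, each having at least one edge, and let $\ex(n,\cF)$ be the largest number of edges in an $n$-vertex $k$-graph containing no member of $\cF$. The ratio $\ex(n,\cF)/\binom nk$ is non-increasing in $n$~\cite{KNS}, and its limit $\pi(\cF)$ is the \emph{Tur\'an density} of $\cF$. We write $\Pi^{(k)}$ for the set of Tur\'an densities of single $k$-graphs and $\Pi^{(k)}_\infty$ for the corresponding set for arbitrary families.

For $k=2$, the Erd\H{o}s--Stone--Simonovits theorem~\cite{ESi,ESt} says that the density of a graph is decided by which cliques it maps to homomorphically. The possible values are $0,1/2,2/3,\dots$, and they accumulate only at $1$. Erd\H{o}s conjectured that some of this discreteness persists for every $k$, in that each $\alpha\in[0,1)$ is a \emph{jump}, meaning that some interval $(\alpha,\alpha+c)$ avoids $\Pi^{(k)}_\infty$. Frankl and R\"odl~\cite{FR} refuted this. It is now known that $\Pi^{(k)}_\infty$ contains intervals for all $k\ge3$~\cite{LP}, that $4/9$ is not a jump for $k=3$~\cite{LM}, and, by a construction of Gu (see~\cite{GS}), that $k!/k^k$ is not a jump for $k\ge5$. The lower end of $\Pi^{(3)}_\infty$ is much less well understood. Its smallest positive element is $2/9$~\cite{E}, and Baber and Talbot~\cite{BT} used flag algebras to find an interval of jumps running from $0.2299$ to about $0.2316$. Erd\H{o}s's question of whether $2/9$ is a jump is open.

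For single forbidden hypergraphs, the failure of discreteness was established by Conlon and Sch\"ulke~\cite{CS1,CS2}.

\begin{theorem}\label{thm:CS}
If $k\ge3$, then infinitely many points of $[0,1)$ are accumulation points of $\Pi^{(k)}$. For $k=3$, one of them is $1/2$.
\end{theorem}

Further accumulation points were constructed by Ai, Ding, Liu and Yang~\cite{ADLY}. These results show that the picture for graphs eventually breaks down, but they do not say where. We know of no accumulation point of $\Pi^{(3)}$ below $1/2$ in the literature. Here we find the first one to within $0.0005$.

\begin{theorem}\label{thm:main}
The smallest accumulation point of $\Pi^{(3)}$ lies between $0.23157$ and $0.23206$.
\end{theorem}

To state the precise result, put $\gamma_0=0$ and $\gamma_{j+1}=f(\gamma_j)$, where
\[
f(\theta)=\max_{0\le t\le1}\Big(\tfrac32\,t(1-t)^2+\theta t^3\Big).
\]
This sequence is strictly increasing, with
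\[
\gamma_1=\frac29,\qquad \gamma_2=\frac{189+15\sqrt5}{961}=0.231572\ldots,\qquad \gamma_\infty:=\lim_{j\to\infty}\gamma_j=\sqrt3-\frac32=0.232050\ldots.
\]
We write $F\to G$ if there is a homomorphism from $F$ to $G$, that is, a map of the vertices taking edges to edges. The \emph{Lagrangian} $\lambda(G)$ is the largest limiting edge density of blow-ups of $G$.

\begin{theorem}\label{thm:extended}
The following statements hold.
\begin{enumerate}[label=\textup{\Roman*.}]
\item There is a finite collection $\mathcal G$ of $3$-graphs such that every $3$-graph $F$ with $\pi(F)<\gamma_2$ satisfies
\[
\pi(F)=\max\{\lambda(G):\ G\in\mathcal G,\ F\not\to G\}.
\]
In particular, $\Pi^{(3)}\cap[0,\gamma_2)$ is finite.
\item For every $j\in\{1,2,\dots\}\cup\{\infty\}$, there is an explicit $3$-graph $F_j$ with $\pi(F_j)=\gamma_j$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} follows at once. Part~I is an Erd\H{o}s--Stone--Simonovits theorem for $3$-graphs of small Tur\'an density, with $\mathcal G$ in the role of the cliques. Part~II shows that no such theorem can hold for all densities below $\gamma_\infty$. The last graph in Part~II is $F_\infty=\{123,124,345,146,267\}$.

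Part~I rests on a result that applies at all densities and to arbitrary families. For $m\ge2$, the \emph{ladder} $\Lambda_m$ is the $3$-graph with vertices $a_1,\dots,a_{m-1},b_1,\dots,b_m$ and edges $a_ib_ib_j$ for $1\le i<j\le m$. (This is the ladder of Li and Liu~\cite{LL}, which differs from the one in~\cite{CS2}.)

\begin{theorem}\label{thm:ladder}
For every $m\ge2$, there is an $N$ with the following property. If a family $\cF$ of $3$-graphs has a member $F$ with $F\to\Lambda_m$, then $\pi(\cF)=\lambda(G)$ for some $3$-graph $G$ with at most $N$ vertices. In particular, such families have only finitely many different Tur\'an densities.
\end{theorem}

Thus the jumping conjecture for $3$-graphs becomes true once a single ladder is forbidden. For comparison, the expansion of $K_m$ maps to $\Lambda_m$, and its Tur\'an density was determined by Mubayi~\cite{M}. In that case the bound on $|V(G)|$ is immediate, whereas a $3$-graph in which every pair lies in an edge can be arbitrarily large and still have no long ladder.

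The closest earlier result is a compactness theorem of Li and Liu~\cite{LL}, proved in their study of uniform Tur\'an densities. It says that a limit of Lagrangians of ladder-free palettes is attained by a finite palette which maps into infinitely many terms of the sequence. This excludes strictly increasing sequences, but not decreasing ones, and it is the latter that matter for jumps. Like them, we view the Hessian at an optimal weighting as a squared distance. The additional ingredient here is a third-order perturbation, given in Lemma~\ref{lem:sparse}.

\section{Preliminaries}\label{sec:pre}

From now on, all hypergraphs are $3$-graphs. For vertices $u,v$ of $G$, let $N(uv)$ be the set of $w$ such that $uvw$ is an edge, so that $N(uu)=\emptyset$. The \emph{link} of $v$ is the graph of all pairs that form an edge with $v$. For $\xi,\eta,\zeta\in\mathbb R^{V(G)}$, put
\[
T(\xi,\eta,\zeta)=\sum\xi_u\eta_v\zeta_w,
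\]
where the sum is over the ordered triples $(u,v,w)$ forming an edge. We identify each vertex with its unit vector and write $\xi(A)=\sum_{v\in A}\xi_v$. Then $\lambda(G)$ is the maximum of $T(x,x,x)$ over all probability vectors $x$, and it is at least $2/9$ if $G$ has an edge.

We use the following standard consequence of supersaturation (see~\cite[Sections 2 and 3]{K}).

\begin{theorem}\label{thm:hom}
For a finite family $\cF$, the density $\pi(\cF)$ is the supremum of $\lambda(G)$ over all $G$ such that $F\not\to G$ for every $F\in\cF$.
\end{theorem}

Given a nonnegative vector $x$, the \emph{weight} of a set of pairs is the sum of $x_ux_v$ over its members $uv$. By the Motzkin--Straus theorem~\cite{MS}, a triangle-free graph on a vertex set $A$ has weight at most $x(A)^2/4$.

Call $G$ \emph{minimal} if it has an edge and deleting any vertex lowers its Lagrangian. Every $3$-graph with an edge has a minimal induced subgraph with the same Lagrangian. Whenever $G$ is minimal, we fix a probability vector $x$ attaining $\lambda(G)$ and set
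\[
d(u,v)=T(u,v,x)=x(N(uv)),\qquad Q(\xi)=-T(\xi,\xi,x).
\]

\begin{lemma}\label{lem:basic}
Let $G$ be minimal.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every $x_v$ is positive, and every link has weight $\lambda(G)/2\ge1/9$.
\item If $\xi$ has sum zero and $x+\xi\ge0$, then $T(\xi,\xi,\xi)\le3Q(\xi)$.
\item The form $Q$ is positive semidefinite on vectors of sum zero, and $\sqrt d$ is a metric on $V(G)$. In particular, every pair of distinct vertices lies in an edge.
\end{enumerate}
\end{lemma}

\begin{proof}
Minimality gives $x>0$. By Lagrange multipliers, the numbers $T(v,x,x)$ are all equal, and their $x$-average is $\lambda(G)$. This proves (a). If $\xi$ has sum zero, it follows that
\[
T(x+\xi,x+\xi,x+\xi)=\lambda(G)-3Q(\xi)+T(\xi,\xi,\xi),
\]
which gives (b). Applying (b) to small multiples of $\xi$ shows that $Q(\xi)\ge0$. Since $Q(u-v)=2d(u,v)$, the function $\sqrt d$ satisfies the triangle inequality. Finally, if $u\ne v$ and $d(u,v)=0$, then $x+x_v(u-v)$ is also optimal and vanishes at $v$, contrary to minimality.
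\end{proof}

\section{Proof of Theorem~\ref{thm:ladder}}

Fix $m\ge2$. An \emph{$m$-ladder in $G$} consists of vertices $a_1,\dots,a_{m-1},b_1,\dots,b_m$ such that $a_ib_ib_j$ is an edge whenever $i<j$. The $a_i$ need not be distinct. We will prove the following.

\begin{proposition}\label{prop:ladder}
There is an $N=N(m)$ such that every minimal $3$-graph without an $m$-ladder has at most $N$ vertices.
\end{proposition}

This implies Theorem~\ref{thm:ladder}. Indeed, if $F\to\Lambda_m$ and $F\not\to G$, then $G$ has no $m$-ladder, so for finite $\cF$ the result follows from Theorem~\ref{thm:hom}. For infinite $\cF$, the monotonicity of $\ex(n,\cF)/\binom n3$ shows that $\pi(\cF)$ is the infimum of the densities of the finite subfamilies containing $F$. These densities lie in a finite set, so the infimum is one of them.

The idea behind Proposition~\ref{prop:ladder} is as follows. A large $3$-graph without ladders has a set $X$ on which every link is sparse. The pairs in $X$ must then be covered by many different vertices, and many of those are close to each other in the metric $\sqrt d$. Concentrating their weight on one vertex $s$, and the weight of $X$ on a pair covered by $s$, turns out to increase $T(x,x,x)$. Some care is needed because the weights may lie on many different scales.

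For a minimal $G$ with more than $n\ge1$ vertices, let $\tau_n>0$ be the total weight of the vertices other than the $n$ heaviest, with ties broken arbitrarily.

\begin{lemma}\label{lem:clusters}
For all $n\ge1$ and $\kappa>0$, there is an $R$ with the following property. If $G$ is minimal, has more than $n$ vertices and has no $m$-ladder, then $V(G)$ can be split into at most $R$ parts so that $d(u,v)\le\kappa\tau_n$ whenever $u$ and $v$ are in the same part.
\end{lemma}

\begin{proof}
Let $Y$ be a maximal set in which any two distinct vertices have $d(u,v)>\kappa\tau_n/4$. Assigning each vertex to a nearest member of $Y$ gives a partition of the required kind, so it is enough to bound $|Y|$.

Let $\omega$ be the average of two probability vectors: the uniform one on the $n$ heaviest vertices, and the normalised restriction of $x$ to the other vertices. For distinct $u,v\in Y$, we have
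\[
\omega(N(uv))\ge\beta:=\min\{1/(2n),\kappa/8\},
\]
according as $N(uv)$ does or does not contain one of the $n$ heaviest vertices. Put $Y_1=Y$. Given a nonempty $Y_i\subseteq Y$, pick $b_i\in Y_i$. By averaging over $\omega$, there is a vertex $a_i$ for which $Y_{i+1}=N(a_ib_i)\cap Y_i$ has at least $\beta(|Y_i|-1)$ elements. If $|Y|$ were large in terms of $m$ and $\beta$, then $Y_m$ would be nonempty and we would have an $m$-ladder.
\end{proof}

\begin{lemma}\label{lem:sparse}
For all $n\ge1$ and $\kappa>0$, there is an $\eps>0$ with the following property. Let $G$ be minimal, with more than $n$ vertices and no $m$-ladder. Then there is no set $X$ of at least two vertices supporting probability vectors $\nu$ and $\sigma$ such that $\kappa\tau_n\nu\le x$ and
\begin{equation}\label{eq:sparse}
\nu(N(bs))\le1/8\quad\text{and}\quad\sigma(N(bs))\le\eps\qquad\text{for all }b\in X,\ s\in V(G).
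\end{equation}
\end{lemma}

\begin{proof}
Let $K$ be a large absolute constant, take $R$ from Lemma~\ref{lem:clusters}, and put
\[
\eps=\tfrac18\min\{1/n,\ 1/(KR),\ \kappa/K^2\}.
\]
Suppose that $X,\nu,\sigma$ exist. Write $\mu=\kappa\tau_n$, and let $\delta>0$ be the largest value of $d$ on pairs from $X$, attained at $c_1,c_2$ say. The triangle inequality gives $d(c_1,v)+d(c_2,v)\ge\delta/2$ for every $v$, so $T(c,\sigma,x)\ge\delta/4$ for some $c\in\{c_1,c_2\}$. Let $S$ be the union of the sets $N(uv)$ with $u,v\in X$. Then
\begin{equation}\label{eq:covers}
\delta/4\le\sum_{s\in S}x_s\,\sigma(N(cs))\le\eps\,x(S).
\end{equation}
Each vertex of $S$ has weight at most $\delta$, so $x(S)\le\tau_n+n\delta$. Together with~\eqref{eq:covers}, this gives $\delta\le8\eps\tau_n\le\mu/K^2$. Also by~\eqref{eq:covers}, some part $P$ of the partition from Lemma~\ref{lem:clusters} satisfies $x(P\cap S)\ge\delta/(4\eps R)\ge2K\delta$. Hence $W=K\delta$ satisfies
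\[
W\le x(P)/2\qquad\text{and}\qquad W\le\mu/K.
\]

Choose $s\in P\cap S$ and $u,v\in X$ such that $uvs$ is an edge. Let $\rho$ be the normalised restriction of $x$ to $P$, and define
\[
\xi=\tfrac\mu4(u+v-2\nu),\qquad\zeta=W(s-\rho).
\]
Both vectors have sum zero. Since $\mu\nu\le x$ and $2W\rho\le x$, we have $x+\xi+\zeta\ge0$. Lemma~\ref{lem:basic} therefore gives
\begin{equation}\label{eq:opt}
T(\xi+\zeta,\xi+\zeta,\xi+\zeta)\le3Q(\xi+\zeta)\le6Q(\xi)+6Q(\zeta).
\end{equation}

We estimate the terms of~\eqref{eq:opt}, with all implied constants absolute. The vector $\bar\xi=\frac\mu4(u+v+2\nu)$ is supported on $X$ and has sum $\mu$, so $T(\bar\xi,\bar\xi,x)\le\mu^2\delta$. It follows that
\[
Q(\xi)\le\mu^2\delta\qquad\text{and}\qquad|T(\xi,\xi,W\rho)|\le\mu^2\delta.
\]
In the expansion of $T(\xi,\xi,\xi)$, the terms involving only $u$ and $v$ vanish, because an edge has three distinct vertices. Each remaining term has a factor $\mu\nu\le x$, so $T(\xi,\xi,\xi)=O(\mu^2\delta)$. Since $d\le\mu$ on $P$, we have $Q(\zeta)\le4\mu W^2$. Trivially, $T(\xi,\zeta,\zeta)$ and $T(\zeta,\zeta,\zeta)$ are also $O(\mu W^2)$. Thus~\eqref{eq:opt} reduces to
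\[
W\,T(\xi,\xi,s)\le O(\mu^2\delta+\mu W^2)=O(\mu^2W/K).
\]
On the other hand, $uvs$ is an edge, so~\eqref{eq:sparse} gives
\[
T(\xi,\xi,s)\ge\frac{\mu^2}{16}\Big(2-4\nu(N(us))-4\nu(N(vs))\Big)\ge\frac{\mu^2}{16}.
\]
This is a contradiction when $K$ is large enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ladder}]
Suppose there is a sequence of minimal $3$-graphs without $m$-ladders whose orders tend to infinity. In each of them, list the vertices as $v_1,v_2,\dots$ in order of decreasing weight. All limits below are taken along this sequence. After passing to a subsequence, we may assume that $x_{v_{n+1}}/\tau_n$ converges for every $n\ge1$.

\smallskip
\emph{Case 1: the limit is zero for some $n$.}
Let $X_1=\{v_i:i>n\}$ and $\kappa_1=1$. Suppose that we have defined $X_i\subseteq X_1$ with $x(X_i)\ge\kappa_i\tau_n$, where $\kappa_i>0$ is constant along the sequence. Consider
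\begin{equation}\label{eq:star}
\max\big\{x(N(ab)\cap X_i)/\tau_n:\ b\in X_i,\ a\in V(G)\big\}.
\end{equation}
If this does not tend to zero, pass to a subsequence on which it is at least some $\kappa_{i+1}>0$. Let $a_i,b_i$ attain the maximum and put $X_{i+1}=N(a_ib_i)\cap X_i$. Reaching $X_m$ would produce an $m$-ladder, so~\eqref{eq:star} tends to zero for some $i<m$.

For this $i$, take $X=X_i$ and let $\nu=\sigma$ be the normalised restriction of $x$ to $X$. Then $\kappa_i\tau_n\nu\le x$. Moreover, $|X|\to\infty$, because each vertex of $X$ has weight $o(\tau_n)$. Far enough along the sequence, this contradicts Lemma~\ref{lem:sparse}.

\smallskip
\emph{Case 2: the limit is positive for every $n$.}
Call a set of indices $i_1<\dots<i_m$ \emph{forward} if, for some vertex $s$, the set $N(v_{i_1}s)$ contains $v_{i_2},\dots,v_{i_m}$. Call it \emph{backward} if, for some $s$, the set $N(v_{i_m}s)$ contains $v_{i_1},\dots,v_{i_{m-1}}$. By a diagonal argument, we may assume that the status of each $m$-set is eventually constant along the sequence. Ramsey's theorem gives an infinite set $J\subseteq\mathbb N$ whose $m$-subsets all have the same eventual status.

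If these $m$-sets were forward, then the intervals of length $m$ among the first $2m-1$ elements of $J$ would give an $m$-ladder. If they were backward, the same would hold with the order reversed. So they are neither. Consequently, for any finite $J'\subseteq J$, the set $X=\{v_i:i\in J'\}$ eventually satisfies
\begin{equation}\label{eq:bounded}
|N(bs)\cap X|<2m\qquad\text{for all }b\in X,\ s\in V(G).
\end{equation}

Let $J_0$ consist of the first $16m$ elements of $J$, and let $n=\max J_0$. There is a constant $\kappa>0$ such that eventually $x_{v_i}\ge x_{v_{n+1}}\ge\kappa\tau_n$ for all $i\in J_0$. Take $\eps$ from Lemma~\ref{lem:sparse}, and only then choose a finite $J'$ with $J_0\subseteq J'\subseteq J$ and $|J'|\ge2m/\eps$. Let $\nu$ be uniform on $\{v_i:i\in J_0\}$ and $\sigma$ uniform on $X=\{v_i:i\in J'\}$. By~\eqref{eq:bounded}, these eventually contradict Lemma~\ref{lem:sparse}.
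\end{proof}

\section{Proof of Theorem~\ref{thm:extended}}

Both parts use the following $3$-graphs. Let $B_0$ be a single vertex $z$, and obtain $B_{j+1}$ from $B_j$ by adding two new vertices that form an edge with every old vertex. Explicitly, $B_j$ has vertices $u_1,w_1,\dots,u_j,w_j,z$, in this order, and its edges are the triples $u_iw_iv$ with $v$ later than $w_i$. Giving total weight $t$ to the old vertices shows that $\lambda(B_{j+1})=f(\lambda(B_j))$, so $\lambda(B_j)=\gamma_j$. This construction is a variant of one of Mubayi and R\"odl~\cite{MR}. Densities of recursive constructions of this kind are realised by finite families, by a theorem of Pikhurko~\cite{P}.

The maximum defining $\gamma_2=f(2/9)$ occurs at $t=(18-3\sqrt5)/31$, which gives the value stated in the introduction. Also,
\[
\max_{0\le t<1}\frac{\frac32t(1-t)^2}{1-t^3}=\sqrt3-\frac32,
\]
with the maximum at $t=(\sqrt3-1)/2$. Hence $\theta<f(\theta)<\sqrt3-3/2$ whenever $0\le\theta<\sqrt3-3/2$. As $f$ is continuous, the $\gamma_j$ increase strictly to $\sqrt3-3/2$.

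\subsection{Part I}
Let $\pi(F)<\gamma_2$. We will show that, for a large absolute constant $m$, no minimal $G$ with $F\not\to G$ contains an $m$-ladder. By Theorem~\ref{thm:hom} and Proposition~\ref{prop:ladder}, we may then take $\mathcal G$ to consist of all $3$-graphs with at most $N(m)$ vertices.

The $3$-graph $K_4^-=\{012,013,023\}$ has Lagrangian $8/27>\gamma_2$. By Theorem~\ref{thm:hom}, there are therefore homomorphisms $F\to K_4^-$ and $g\colon F\to B_2$. The preimage of $0$ under the first is a set $A\subseteq V(F)$ which meets every edge of $F$ exactly once.

Suppose that $G$ is minimal, that $F\not\to G$, and that $G$ has an $m$-ladder $a_1,\dots,a_{m-1}$, $b_1,\dots,b_m$. Since $\lambda(G)\le\pi(F)<8/27$, every link of $G$ is triangle-free. For $l<m$, let $E_l$ be the set of quadruples $(p,q,p',q')$ of vertices for which
\[
pqa_l,\qquad pp'b_l\qquad\text{and}\qquad qq'b_l
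\]
are all edges of $G$.

\begin{claim}\label{claim}
No quadruple lies in three of the sets $E_l$. Hence $\sum_l\mathbb P(E_l)\le2$ for every probability distribution on quadruples.
\end{claim}

\begin{proof}
Suppose that $(p,q,p',q')\in E_i\cap E_j\cap E_k$, where $i<j<k$. Define $\varphi,\psi\colon V(B_2)\to V(G)$ by
\[
\begin{array}{c|ccccc}
 & u_1&w_1&u_2&w_2&z\\ \hline
\varphi& p&q&b_i&b_j&b_k\\
\psi& q'&p'&a_j&a_i&a_i
\end{array}
\]
Take an edge of $B_2$, and apply $\psi$ to any one of its vertices and $\varphi$ to the other two. The result is an edge of $G$. For the three edges containing $u_1w_1$, this follows from the definition of the $E_l$. For $u_2w_2z$, the three results are the ladder edges $a_jb_jb_k$, $a_ib_ib_k$ and $a_ib_ib_j$. So the map that equals $\psi\circ g$ on $A$ and $\varphi\circ g$ elsewhere is a homomorphism $F\to G$, a contradiction.
\end{proof}

Put $\eta=10^{-8}$ and $C_l=\{p:d(p,b_l)\le\eta\}$. Suppose that the pairs in the link of $a_l$ which avoid $C_l$ have weight at least $\eta$. If $p,q,p',q'$ are drawn independently from $x$, then $\mathbb P(E_l)\ge\eta^3$. By the claim, this happens for at most $2\eta^{-3}$ indices $l$. For every other $l$, Lemma~\ref{lem:basic}(a) shows that
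\begin{equation}\label{eq:touch}
\text{the pairs in the link of $a_l$ which meet $C_l$ have weight at least $1/9-\eta$.}
\end{equation}
In particular, $x(C_l)\ge1/10$ for these $l$. Some vertex $y$ therefore lies in $C_l$ for at least a tenth of them. Let $I$ be the set of those $l$ that satisfy~\eqref{eq:touch} and $y\in C_l$. Then $|I|\to\infty$ as $m\to\infty$.

Let $C=\{p:d(p,y)\le4\eta\}$. For $l\in I$, the triangle inequality gives $C_l\subseteq C$, as well as $d(p,b_l)\le9\eta$ for all $p\in C$. In the link of $y$, the pairs meeting $C$ have weight at most $4\eta$, and the others form a triangle-free graph outside $C$. Thus $1/9\le4\eta+(1-x(C))^2/4$, so
\begin{equation}\label{eq:C}
x(C)\le0.334.
\end{equation}
For $h,l\in I$ and $p\in C$, the triangle inequality and the bound $d\le1$ give $d(a_l,p)\le d(a_l,b_h)+6\sqrt\eta$. By~\eqref{eq:touch} and~\eqref{eq:C},
\[
1/9-\eta\le\sum_{p\in C}x_p\,d(a_l,p)\le0.334\big(d(a_l,b_h)+6\sqrt\eta\big),
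\]
and hence
\begin{equation}\label{eq:big}
d(a_l,b_h)\ge0.332.
\end{equation}

Colour a pair $h<l$ from $I$ red if $x(N(a_lb_h)\setminus C)\ge0.01$, and blue otherwise. By~\eqref{eq:C} and~\eqref{eq:big}, a blue pair satisfies $x(C\setminus N(a_lb_h))\le0.012$. If $m$ is large enough, Ramsey's theorem gives a monochromatic set $I'\subseteq I$ with $|I'|>200/\eta+1$. In each colour we now contradict Claim~\ref{claim}, using the fact that $d(q,b_l)>\eta$ whenever $q\notin C$ and $l\in I$.

Suppose that $I'$ is red, and let $h=\min I'$. Fix $p=b_h$ and $p'=a_h$, and draw $q,q'$ independently from $x$. For each $l\in I'\setminus\{h\}$, the triple $pp'b_l$ is a ladder edge. With probability at least $0.01$ we have $q\in N(a_lb_h)\setminus C$, and given this, $qq'b_l$ is an edge with probability more than $\eta$. So $\mathbb P(E_l)\ge0.01\eta$ for all these $l$, a contradiction.

Suppose that $I'$ is blue, and let $h=\max I'$. Fix $p'=a_h$, and draw $p,q,q'$ independently from $x$. Let $l\in I'\setminus\{h\}$. In the link of $a_l$, the pairs inside $C$ have weight at most $0.334^2/4<0.028$. By~\eqref{eq:touch}, the pairs with exactly one vertex in $C$ have weight at least $0.083$. Those whose vertex in $C$ is not in $N(a_hb_l)$ account for at most $0.012$ of this. So, with probability at least $0.07$, both $pqa_l$ and $pp'b_l$ are edges and $q\notin C$. Hence $\mathbb P(E_l)\ge0.07\eta$, which is again a contradiction. This proves Part~I.

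\subsection{Part II}
We first solve the extremal problem for $3$-graphs in which every link is a \emph{star forest}, that is, a graph whose components are stars or isolated vertices.

\begin{lemma}\label{lem:stars}
If every link of $G$ is a star forest and $\lambda(G)>\gamma_j$, where $j\ge0$ is an integer, then $G$ contains $B_{j+1}$.
\end{lemma}

\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. For $j\ge1$, we may assume that $G$ is minimal, and we have $\lambda:=\lambda(G)>2/9$.

Let $u$ be a heaviest vertex. Give each star in its link a centre, taking an endpoint of largest weight when the star is a single edge, and let $w$ be a heaviest centre. Let $U$ be the set of vertices outside $\{u,w\}\cup N(uw)$, and write
\[
\beta=x_w,\qquad s=x_u+x_w,\qquad d=d(u,w),\qquad r=x(U),
\]
so that $s+d+r=1$ and $2\beta\le s$. Apart from the star at $w$, the link of $u$ lies inside $U$ and has centres of weight at most $\beta$. If $r\ge2\beta$, this part has weight at most $\beta(r-\beta)$, so
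\[
\lambda/2\le\beta(d+r-\beta)\le\beta(1-3\beta)\le1/12,
\]
which is false. Hence $r<2\beta\le s$, and in particular $r<1/2$. By the Motzkin--Straus bound,
\begin{equation}\label{eq:linku}
\lambda/2\le\beta d+r^2/4.
\end{equation}

If $|N(uw)|=1$, then $d\le\beta\le x_u$ and so $\beta d\le(1-r)^2/9$. As $r<1/2$, this makes the right-hand side of~\eqref{eq:linku} at most $1/9$, a contradiction. So $|N(uw)|\ge2$. It follows that $u$ is the centre of a star in the link of $w$, and that the rest of this link also lies inside $U$.

Suppose that $U$ is nonempty. The links of $u$ and $w$ each have weight at most $r^2/4$ inside $U$, so
\[
\sum_{v\in U}x_v\big(x_ud(u,v)+x_wd(w,v)\big)\le sr^2/2.
\]
Thus there is a $v\in U$ in whose link the pairs meeting $\{u,w\}$ have weight at most $sr/2$. The remainder of that link is triangle-free, so
\[
\frac\lambda2\le\frac{sr}2+\frac{(1-s)^2}4.
\]
On the other hand, \eqref{eq:linku} and $r\le s$ give
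\[
\frac\lambda2\le\frac s2(1-s-r)+\frac{r^2}4\le\frac{s(1-s)}2-\frac{sr}4.
\]
Adding twice the second inequality to the first yields $3\lambda/2\le(1-s)(1+3s)/4\le1/3$, contradicting $\lambda>2/9$.

So $U$ is empty, and the edges meeting $\{u,w\}$ are exactly the triples containing $uw$. For $G'=G-u-w$, it follows that $\lambda\le f(\lambda(G'))$, and therefore $\lambda(G')>\gamma_{j-1}$. By induction, $G'$ contains $B_j$, and so $G$ contains $B_{j+1}$.
\end{proof}

To \emph{join $y$ to $y'$}, where possibly $y=y'$, means to add six new vertices $v,p,p',\tilde y,s,s'$ and the five edges
\[
vpy,\qquad vp'y,\qquad pp's,\qquad vp'\tilde y,\qquad \tilde yy's'.
\]
The edges through $s$ and $s'$ serve only to keep two vertices distinct under homomorphisms, as in Mubayi's expansions~\cite{M}. For finite $j\ge1$, let $F_j$ be obtained from vertices $y_1,\dots,y_{2j}$ by joining $y_i$ to $y_h$ for all $h<i$. Let $F_\infty$ be obtained by joining a single vertex to itself. This is the $3$-graph given in the introduction.

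\smallskip
\emph{Lower bounds.}
Let $\ell\ge1$ be finite. The only pairs of $B_\ell$ that lie in more than one edge are $u_iw_i$ with $i<\ell$. Consider a homomorphism $\varphi$ to $B_\ell$ from a $3$-graph in which $y$ is joined to $y'$. Since $\varphi(p)\ne\varphi(p')$, the pair $\varphi(v)\varphi(y)$ lies in two edges, so it is some $u_iw_i$ with $i<\ell$. The pair $\varphi(v)\varphi(p')$ then lies in just one edge, which forces $\varphi(\tilde y)=\varphi(y)$. Therefore
\[
\varphi(y)\in\{u_1,w_1,\dots,u_{\ell-1},w_{\ell-1}\}\qquad\text{and}\qquad\varphi(y)\ne\varphi(y').
\]
In particular, $F_\infty\not\to B_\ell$ for every $\ell$. For finite $j$, a homomorphism $F_j\to B_j$ would send the $2j-1$ vertices $y_2,\dots,y_{2j}$ injectively into a set of size $2j-2$. By Theorem~\ref{thm:hom}, $\pi(F_j)\ge\gamma_j$ for every $j\le\infty$.

\smallskip
\emph{Upper bounds.}
Let $G$ be minimal with $\lambda(G)>\gamma_j$. We must show that $F_j\to G$.

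Suppose first that the link of some vertex $v_0$ is not a star forest. Then it contains a walk $q_0q_1q_2q_3$ with $q_0\ne q_2$ and $q_1\ne q_3$. Send all the initial vertices of $F_j$ to $q_1$. In each join, send $v,p,p',\tilde y$ to $v_0,q_0,q_2,q_3$, respectively, and send $s$ and $s'$ into $N(q_0q_2)$ and $N(q_1q_3)$. These two sets are nonempty by Lemma~\ref{lem:basic}(c), and the resulting map is a homomorphism.

Suppose now that every link is a star forest. If $j=\infty$, then Lemma~\ref{lem:stars} shows that $G$ contains $B_\ell$ for every $\ell$, which is absurd. If $j$ is finite, then $G$ contains $B_{j+1}$, and it is enough to map $F_j$ there. Send $y_1,\dots,y_{2j}$ bijectively to $u_1,w_1,\dots,u_j,w_j$. In the join of $y_i$ to $y_h$, send $\tilde y$ to the image of $y_i$ and $v$ to the other vertex of the same pair $u_lw_l$. Send $p,p',s$ to $u_{j+1},w_{j+1},z$, respectively. Every pair of $B_{j+1}$ lies in an edge, so there is also a suitable image for $s'$.

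By Theorem~\ref{thm:hom}, $\pi(F_j)\le\gamma_j$. This completes the proof of Theorem~\ref{thm:extended}.

\section{Concluding remarks}

Theorem~\ref{thm:main} stops short of identifying the first accumulation point of $\Pi^{(3)}$ exactly. We conjecture that it is $\sqrt3-3/2$. This would follow if every sufficiently large minimal $3$-graph $G$ with $\gamma_2\le\lambda(G)<\gamma_\infty$ admitted maps $\varphi,\psi$ like those in Claim~\ref{claim} from $B_j$, with $j\to\infty$ as $|V(G)|\to\infty$. Our argument supplies them only for $j=2$. It also gives no explicit bound on $N(m)$, so we cannot list the finitely many densities below $\gamma_2$.

We have not settled Erd\H{o}s's question of whether $2/9$ is a jump for families of $3$-graphs. Part~I of Theorem~\ref{thm:extended} uses the fact that one forbidden $3$-graph maps to both $B_2$ and $K_4^-$, whereas a family may use a different member for each. Our results do restrict a possible counterexample. By Proposition~\ref{prop:ladder}, minimal $3$-graphs whose Lagrangians decrease strictly to $2/9$ must contain ladders of unbounded length. By Part~I, all but finitely many of those Lagrangians would lie outside the closure of $\Pi^{(3)}$.

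Finally, it would be interesting to know whether Theorem~\ref{thm:ladder} extends to all uniformities, with each vertex $a_i$ of the ladder replaced by a set of $k-2$ vertices.

\end{document}
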